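\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kh}{\mathfrak h}
\newcommand{\kl}{\mathfrak l}
\newcommand{\kr}{\mathfrak r}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\hB}{\widehat B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
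\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\leb}{Leb}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{d}
\newcommand{\bfparagraph}[1]{\par\medskip\noindent{\bfseries #1}}

\title{Equidistribution of periodic orbits at the optimal scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=G/\Lambda$ be a congruence quotient of a semisimple group. Let $Y\subseteq X$ be a periodic orbit of a semisimple subgroup with no compact factor and finite centralizer. We determine the scales at which $Y$ is equidistributed. Equidistribution holds at scale $r$ if and only if $\vol(Z)r^{\codim Z}$ is large for every proper periodic orbit $Z\supseteq Y$, and the error is a negative power of the least of these numbers. This makes the theorem of Einsiedler, Margulis and Venkatesh sharp in the scale, up to a constant factor. We also compute the volume of the $r$-neighborhood of $Y$, up to constants, for all $r$.

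In particular, Hecke points and finite orbits of Zariski-dense subgroups equidistribute down to the scale of their mean spacing. We use a uniform spectral gap, but no form of temperedness and no density hypothesis. The proof carries out a unipotent shearing argument inside a single microscopic box, whose shape is found by solving an extremal problem.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}

Let $\bG$ be a semisimple $\Q$-group such that $G=\bG(\R)$ is connected. Let $\Lambda\subseteq\bG(\Q)$ be a congruence subgroup and $X=G/\Lambda$. Let $H\subsetneq G$ be a connected semisimple subgroup without compact factors, whose Lie algebra $\kh$ has trivial centralizer in $\kg$. These are the assumptions of \cite{EMV}.

A connected Lie subgroup $L$ with $H\subseteq L\subseteq G$ is called \emph{intermediate}. By a \emph{periodic orbit} we mean a closed orbit $Z=Lx$ of an intermediate subgroup that carries an $L$-invariant probability measure $m_Z$. Fix a right-invariant Riemannian metric on $G$ and give $X$ the quotient metric. We write $\vol(Z)$ for the Riemannian volume of $Z$ divided by that of $X$, and $Z^{(r)}$ for the $r$-neighborhood of $Z$ in $X$.

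Einsiedler, Margulis and Venkatesh \cite{EMV} proved that a periodic $H$-orbit $Y$ equidistributes at a polynomial rate, unless it lies in a proper periodic orbit of small volume. B\'enard and He \cite[Corollary 1.5]{BH} proved polynomial equidistribution for finite orbits of Zariski-dense subgroups of simple groups, as a consequence of their theorem on random walks. Both results reach scales that are a small, unspecified negative power of the size of the orbit. We ask at which scale equidistribution really stops.

\bfparagraph{Equidistribution at the optimal scale.}
To compare probability measures at a scale $r\in(0,1]$, set
\[
\cW_r(\nu,\nu')=\sup\bigl\{|\nu(f)-\nu'(f)|\,:\,\|f\|_\infty\le1,\ \Lip(f)\le 1/r\bigr\}.
\]
There is an evident obstruction. If $Y$ lies in a periodic orbit $Z\ne X$, then $Y^{(r)}$ has measure $O(\vol(Z)r^{\codim Z})$. Accordingly, put
\[
N(Y,r)=\min\bigl\{\vol(Z)\,r^{\codim Z}\,:\,Z\text{ periodic},\ Y\subseteq Z\subsetneq X\bigr\}.
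\]
Our main theorem says that there is no other obstruction.

\begin{thm}[Optimal scale]\label{thm:main}
There exists $c>0$ such that for every periodic $H$-orbit $Y$ and every $r\in(0,1]$,
\[
\bigl(1+N(Y,r)\bigr)^{-1}\ \ll\ \cW_r(m_Y,m_X)\ \ll\ \bigl(1+N(Y,r)\bigr)^{-c}.
\]
\end{thm}

Thus $\cW_{r_i}(m_{Y_i},m_X)\to0$ if and only if $N(Y_i,r_i)\to\infty$, however slowly. When $H$ is a maximal connected subgroup, the threshold is $r=\vol(Y)^{-1/\codim Y}$. In that case $Y$ is equidistributed as soon as a ball of radius $r$ is expected to meet many sheets of $Y$.

\begin{remark}
For small $r$, the convolution of a function bounded by $1$ with the normalized indicator of the $r$-ball of $G$ is $O(1/r)$-Lipschitz. So the theorem bounds the total variation distance from $m_X$ to the corresponding smoothing of $m_Y$. In particular, $m_Y$ gives nearly the expected mass to most balls of radius $r$ once $N(Y,r)$ is large.
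\end{remark}

\bfparagraph{The shape of an orbit at every scale.}
Theorem \ref{thm:main} comes from a description that remains valid below the threshold. For $r=1$, it is the main theorem of \cite{EMV}, up to the choice of test functions.

\begin{thm}[Structure at scale $r$]\label{thm:structure}
There exists $c>0$ with the following property. For every periodic $H$-orbit $Y$, every $r\in(0,1]$ and every $N\ge1$, there is a periodic orbit $Z\supseteq Y$ such that
\[
\vol(Z)\,r^{\codim Z}\le N\qquad\text{and}\qquad \cW_r(m_Y,m_Z)\ll N^{-c}.
\]
\end{thm}

\begin{thm}[Volume of tubes]\label{thm:tube}
For every periodic $H$-orbit $Y$ and every $r\in(0,1]$,
\[
m_X\bigl(Y^{(r)}\bigr)\simeq\min\{1,N(Y,r)\}.
\]
\end{thm}

\bfparagraph{Finite orbits and Hecke points.}
For the lattices considered here, we obtain the optimal scale in \cite[Corollary 1.5]{BH}.

\begin{corollary}[Finite orbits]\label{cor:finite}
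Assume that $\bG$ is simply connected and that $G$ is non-compact with simple Lie algebra. Let $\Gamma\subseteq G$ be a finitely generated subgroup that is Zariski-dense in $\bG$. There exist $C,c>0$ such that for every finite $\Gamma$-orbit $F\subseteq X$, with uniform probability measure $m_F$, and every $r\in(0,1]$,
\[
\cW_r(m_F,m_X)\le C\bigl(|F|\,r^{\dim G}\bigr)^{-c}.
\]
\end{corollary}

No set of $|F|$ points is equidistributed below the scale $|F|^{-1/\dim G}$. The next two examples follow by testing against $\min(1,\dist(\cdot,F)/r)$ and $\min(1,\dist(\cdot,Y)/r)$.

\begin{example}
Take $\Gamma=\Lambda=\SL_m(\Z)$ with $m\ge2$, and let $p$ be a prime. The rescaled sublattices of index $p$ in $\Z^m$ form a finite orbit of size $\simeq p^{m-1}$. Hence, outside a subset of measure $O(M^{-c})$, every $g$ in a given compact subset of $\SL_m(\R)$ admits an integer matrix $A$ with
\[
\det A=p,\qquad \|g-p^{-1/m}A\|\le M\,p^{-1/(m+1)}.
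\]
For small $M$, the set of such $g$ has measure $O(M^{m^2-1})$.
\end{example}

\begin{example}
Let $Q$ be a non-degenerate indefinite integral quadratic form in $m\ge3$ variables. It defines a periodic orbit of an orthogonal group in $\SL_m(\R)/\SL_m(\Z)$, of volume $V$ say. Consider the variety of real forms of the same signature and of determinant $\pm1$, which has dimension $s=m(m+1)/2-1$. Outside a subset of measure $O(M^{-c})$, every point in a given compact part of this variety is within $MV^{-1/s}$ of a rescaled form $\SL_m(\Z)$-equivalent to $Q$. The exponent $1/s$ cannot be improved.
\end{example}

\bfparagraph{Related works.}
Qualitative equidistribution of periodic orbits is due to Mozes and Shah \cite{MS}, building on Ratner's theorem \cite{Ratner}. The polynomial theorem \cite{EMV} has been extended to adelic periods and to groups with large centralizer \cite{EMMV,Wieser,ELMW}, always with small exponents. For Hecke points, Clozel, Oh and Ullmo \cite{COU} obtain explicit rates from operator norms.

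Equidistribution at the optimal scale has been studied by spectral methods, following Sarnak's work on optimal covering \cite{Sarnak}. Ghosh, Gorodnik and Nevo \cite{GGN13,GGN18} reach optimal Diophantine exponents when the relevant representation is tempered. Temperedness often fails, and a density hypothesis of Sarnak--Xue type \cite{SX} is the usual substitute. For instance, Jana and Kamber \cite{JK} derive from it the optimal exponent for $\SL_m(\Z[1/p])$ acting on the symmetric space. These methods require a spectral description of the orbit, which is not available for a general pair $H\subseteq G$. Our only automorphic input is the uniform spectral gap already used in \cite{EMV}. Its size affects $c$ and has no effect on the exponent of the scale.

\begin{remark}
The results have some limits. The exponent $c$ is not optimized. We control most balls and not all of them. We keep the centralizer assumption of \cite{EMV}. Finally, exact invariance is essential, so we do not obtain the optimal scale for the random walks of \cite{BH} started at a point with infinite orbit.
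\end{remark}

\subsection{About the proofs}

As in \cite{BH}, we first establish regularity at a small scale and then conclude with a spectral gap. Regularity comes from the principle, due to Margulis and Ratner and made effective in \cite{EMV}, that two nearby generic points of a unipotent flow produce extra invariance. The difficulty is that we cannot afford to lose any power of $r$ or of $\vol(Y)$.

\bfparagraph{Staying at one scale.}
The ergodic theorem on $Y$ only involves derivatives along $H$. It therefore applies to test functions that oscillate arbitrarily fast across $Y$, provided we use boundedly many at a time. So we shear two neighboring sheets only until they are somewhat farther apart than they were. The resulting invariance is microscopic, and we never enlarge it. It suffices to show that the density of a smoothing of $m_Y$ is almost $H$-invariant in $L^1$. The spectral gap then forces this density to be almost constant.

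\bfparagraph{The extremal box.}
When $\kg/\kh$ is reducible, the displacements between sheets could have very different sizes in different directions, and these directions need not span a subalgebra. We measure displacements with \emph{boxes}, which are convex sets compatible with $H$ and with the Lie bracket. Among the boxes that contain enough displacements, we choose one that nearly minimizes a weighted volume. Minimality forces the directions of almost invariance to generate the whole box. No closing lemma is needed.

\subsection{Conventions and notations}

We write $a\ll b$ for $a=O(b)$, and $a\simeq b$ for $a\ll b\ll a$. Constants may depend on $\bG$, $\Lambda$, $H$, the metric, and a fixed order of differentiation. They never depend on the orbit, the scale, the box, or the parameter $\delta$ below. We put $n=\dim G$. The metric gives a Euclidean norm $\|\cdot\|$ on $\kg$. For a subspace $\mathfrak v\subseteq\kg$, we denote by $\mathfrak v(\rho)$ its closed ball of radius $\rho$. Elements $\xi\in\kg$ act on functions by $(\xi f)(x)=\frac{\mathrm d}{\mathrm dt}f(\exp(t\xi)x)|_{t=0}$.

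\section{Reduction of the main results and overview}\label{sec:reduction}

In this section we recall what we need from \cite{EMV}, state one key proposition, and deduce the main results from it.

\subsection{Background}

Fix a homomorphism $\theta:\SL_2(\R)\to H$ whose differential projects non-trivially to every simple ideal of $\kh$. Let $u_t=\exp(t\mathsf n)$ be the image of the upper unipotent subgroup, and let $\mathsf k\in\kh$ generate $\theta(\SO(2))$. Fix a $\Lambda$-stable lattice $\kg_\Z\subseteq\kg_\Q$ closed under brackets. For $x=g\Lambda$, set $\kg_x=\Ad(g)\kg_\Z$.

\begin{proposition}[{\cite[\S\S 3, 6, 17]{EMV}}]\label{pr:EMV}
\leavevmode
\begin{enumerate}
\item[a)] There are finitely many intermediate subgroups, and they are semisimple without compact factors.
\item[b)] There is a compact set $X_0\subseteq X$ with $m_Y(X_0)\ge0.99$ for every periodic $H$-orbit $Y$.
\item[c)] There is $\kappa\in(0,1)$ such that for every periodic orbit $Z$, all smooth vectors $\phi,\psi\in L^2(m_Z)$ of mean zero and all $g\in\SL_2(\R)$,
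\[
|\langle\theta(g)\phi,\psi\rangle|\ll\|g\|^{-\kappa}\bigl(\|\phi\|_2+\|\mathsf k\phi\|_2\bigr)\bigl(\|\psi\|_2+\|\mathsf k\psi\|_2\bigr).
\]
\item[d)] If $x$ lies on a periodic $H$-orbit $Y$, then $\kh\cap\kg_x$ is a lattice in $\kh$ of covolume $\ll\vol(Y)^{O(1)}$.
\end{enumerate}
\end{proposition}

Item c) is the uniform spectral gap given by property $(\tau)$, expressed through matrix coefficients. Item d) is the bound on the discriminant of an orbit in terms of its volume. By a), every intermediate $L\neq G$ satisfies the assumptions made on $H$, so everything proved for $H$ holds for $L$. By b), $\vol(Y)\gg1$. By c), a bi-$\SO(2)$-invariant measure on a large sphere of $\SL_2(\R)$ gives a compactly supported probability measure $\sigma$ on $H$ such that
\begin{equation}\label{eq:gap}
\|\sigma\|_{L^2_0(m_Z)}\le1/2\quad\text{for every periodic orbit }Z.
\end{equation}

For an intermediate $L$, let $\kr_L$ be the orthogonal complement of $\kh$ in $\kl$ for the Killing form of $\kg$. Then $\kl=\kh\oplus\kr_L$ is an $H$-invariant splitting and $\kr_L=\kr_G\cap\kl$. We fix a small constant $r_0>0$, to be decreased finitely many times in Sections \ref{sec:boxes} and \ref{sec:rich}. If $Z\supseteq Y$ is a periodic $L$-orbit, then
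\begin{equation}\label{eq:jac}
\kr_L(r_0)\times Y\to Z,\quad (v,x)\mapsto\exp(v)x\qquad\text{has Jacobian}\simeq1,
\end{equation}
since the Jacobian depends only on $v$. Applying this to the pair $L\subseteq G$ gives
\begin{equation}\label{eq:tube}
m_X\bigl(Z^{(r)}\bigr)\ll\vol(Z)\,r^{\codim Z}\qquad(0<r\le1).
\end{equation}

\subsection{The critical radius}

For periodic orbits $Y\subsetneq Z$, define
\[
\rho(Y,Z)=\Bigl(\frac{\vol Z}{\vol Y}\Bigr)^{1/(\dim Z-\dim Y)},\qquad
\rho_Y=\min\Bigl\{1,\ \min_{Z\supsetneq Y}\rho(Y,Z)\Bigr\}.
\]
Thus $\rho(Y,Z)$ is the spacing that the sheets of $Y$ would have if they were evenly spread in $Z$. The key proposition says that the sheets are separated below $\rho_Y$, and that they fill a larger orbit above it.

\begin{proposition}[Critical radius]\label{pr:key}
There exists $c>0$ such that every periodic orbit $Y\ne X$ has the following two properties. Here $\kr$ denotes the Killing complement in $\kg$ of the Lie algebra of the group defining $Y$.
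\begin{enumerate}
\item[a)] There is a periodic orbit $Z\supsetneq Y$ such that $\cW_r(m_Y,m_Z)\ll(\rho_Y/r)^c$ for all $r\in(0,1]$.
\item[b)] There is $E\subseteq Y$ with $m_Y(E)\ge0.99$ such that $(v,x)\mapsto\exp(v)x$ is injective on $\kr(c\rho_Y)\times E$.
\end{enumerate}
\end{proposition}

We admit it for now. Given $r\in(0,1]$ and $M\ge1$, start from $Y_0=Y$. As long as $Y_i\ne X$ and $\rho_{Y_i}\le r/M$, let $Y_{i+1}$ be given by item a). The dimension increases at each step. We end with a periodic orbit $Z\supseteq Y$ such that
\begin{equation}\label{eq:chain}
\cW_r(m_Y,m_Z)\ll M^{-c},\qquad\text{and either }Z=X\text{ or }\rho_Z>r/M.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Take $M=N^{1/n}$ in \eqref{eq:chain}. If $Z=X$, then $\vol(Z)r^{\codim Z}=1$. Otherwise $\rho(Z,X)>r/M$, which gives $\vol(Z)r^{\codim Z}<M^{\codim Z}\le N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
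For the upper bound we may assume $N(Y,r)\ge2$. Theorem \ref{thm:structure} with $N=N(Y,r)/2$ then forces $Z=X$.

For the lower bound, let $Z$ realize $N(Y,r)$. For $\eps\in(0,1]$, test against $f=\max(0,\eps-\dist(\cdot,Z)/r)$. Then $m_Y(f)=\eps$, while $m_X(f)\ll\eps^2N(Y,r)$ by \eqref{eq:tube}. Take for $\eps$ a small multiple of $(1+N(Y,r))^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tube}]
The upper bound is \eqref{eq:tube}. For the lower bound, take for $M$ a constant so large that \eqref{eq:chain} gives $\cW_r(m_Y,m_Z)\le1/2$. Testing against $\max(0,1-\dist(\cdot,Y)/r)$ yields $m_Z(Y^{(r)})\ge1/2$. This is enough if $Z=X$.

Otherwise, let $E\subseteq Z$ and $\kr$ be given by Proposition \ref{pr:key} b) for $Z$. The set $E\cap Y^{(r)}$ has $m_Z$-measure at least $0.49$. Let $s$ be a small constant multiple of $r$, so that $s\le c\rho_Z$. Then $\exp(\kr(s))(E\cap Y^{(r)})$ lies in $Y^{(2r)}$. By injectivity and \eqref{eq:jac}, its measure is $\gg\vol(Z)r^{\codim Z}\ge N(Y,r)$. Replacing $r$ by $r/2$ concludes the proof.
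\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Here constants may depend on $\Gamma$. If $\Gamma$ has a finite orbit, then after a fixed conjugation $\Gamma\cap\Lambda$ has finite index in $\Gamma$. Each finite $\Gamma$-orbit $F$ splits into $(\Gamma\cap\Lambda)$-orbits of size $\gg|F|$. So we may assume $\Gamma\subseteq\Lambda$. By strong approximation \cite{Nori,Weisfeiler}, the closure of $\Gamma$ in the finite adelic points of $\bG$ is open. Hence the closure $\Lambda_1$ of $\Gamma$ in $\bG(\Q)$, for the congruence topology, is a congruence subgroup.

Let $x=g\Lambda\in F$. Its stabilizer $\Gamma\cap g\Lambda g^{-1}$ is Zariski-dense. So conjugation by $g$ maps a Zariski-dense set of rational points to rational points, and is therefore defined over $\Q$. It follows that $g\Lambda g^{-1}$ is a congruence subgroup. The stabilizer of $x$ in $\Lambda_1$ is then open, whence $F=\Gamma x=\Lambda_1x$.

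We now use the classical passage to a diagonal orbit, as in \cite{EO}. The set
\[
Y=\{(h\Lambda_1,hy):h\in G,\ y\in F\}\subseteq G/\Lambda_1\times X
\]
is a periodic orbit of the diagonal copy of $G$. It has codimension $n$ and volume $\simeq|F|$. The diagonal subalgebra is maximal and has trivial centralizer, so Theorem \ref{thm:main} applies with $N(Y,r)\simeq|F|r^n$.

Fix a Lipschitz bump function $\chi$ on a small neighborhood of the identity in $G$. Let $\|f\|_\infty\le1$ and $\Lip(f)\le1/r$. The function $(h\Lambda_1,z)\mapsto\chi(h)f(h^{-1}z)$, extended by zero, is bounded and $O(1/r)$-Lipschitz. Its integrals against $m_Y$ and against the Haar measure are the same fixed positive multiple of $m_F(f)$ and $m_X(f)$ respectively.
\end{proof}

\subsection{Overview of the paper}

It remains to prove Proposition \ref{pr:key}. By Proposition \ref{pr:EMV} a), we may assume that $Y$ is an $H$-orbit, and we fix it from now on. Section \ref{sec:boxes} introduces \textbf{boxes}. Section \ref{sec:rich} studies the \textbf{displacements between sheets} of $Y$. Section \ref{sec:shear} contains the \textbf{shearing and smoothing} arguments, with constants independent of the box. In Section \ref{sec:extremal} we choose the \textbf{extremal box} and conclude.

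\section{Boxes}\label{sec:boxes}

This section is purely Lie theoretic. Fix an intermediate subgroup $L\ne H$, and write $\kr=\kr_L$ and $d=\dim\kr$. For $v,w\in\kr$, let $v*w$ be the $\kr$-component of $[v,w]$.

Let $\cA\subseteq\operatorname{End}(\kr)$ be the linear span of $\Ad(H)|_\kr$. It is an algebra containing $\ad(\kh)|_\kr$. If $\kr=\bigoplus_\lambda\kr_\lambda$ is the isotypic decomposition under $H$, then $\cA$ is the product of the simple algebras $\cA|_{\kr_\lambda}$. Let $\cA_1$ be the unit ball of $\cA$ for the operator norm.

\begin{definition}
A \emph{body} is a non-empty compact convex set $I\subseteq\kr$ with $\cA_1I\subseteq I$. In particular $I=-I$. Its radius is $\rad(I)=\max_{v\in I}\|v\|$. A \emph{box} is a body $B$ such that $\rad(B)\le r_0$ and $B*B\subseteq B$.
\end{definition}

We take $r_0$ so small that $\kr(\rho)$ is a box for all $\rho\le r_0$. We shall often use the following fact. A symmetric compact convex set $I$ contains a basis $(v_i)$ of its span with $I\subseteq\sum_i[-1,1]v_i$. Indeed, any basis in $I$ of maximal determinant will do. We call such a basis \emph{adapted}.

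Given a body $I$, define bodies $K_j(I)$ by
\[
K_1(I)=I,\qquad K_j(I)=\conv\bigcup_{0<i<j}\cA_1\bigl(K_i(I)*K_{j-i}(I)\bigr).
\]
The next lemma says that a bounded number of brackets turns any body into a box, however degenerate the body is. The resulting boxes resemble the balls of Nagel, Stein and Wainger \cite{NSW}.

\begin{lemma}[Bounded generation]\label{lm:hull}
There exists $D\ge1$ such that, if $r_0$ is small enough, then for every body $I$ of radius at most $r_0$, the set
\[
\langle I\rangle=\conv\bigl(K_1(I)\cup\dots\cup K_D(I)\bigr)
\]
is a box of the same radius.
\end{lemma}

\begin{proof}
Call \emph{monomials} the polynomial maps $\kr^d\to\kr$ built from the $d$ projections by the operations $P\mapsto AP$, with $A\in\cA_1$, and $(P,Q)\mapsto P*Q$. They are homogeneous, and those of degree $j$ span a finite-dimensional space $M_j$. By Noetherianity, the $\R[\kr^d]$-module generated by all monomials is generated by finitely many of them, say $P_1,\dots,P_s$. Let $D$ bound their degrees.

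Let $\mathbf v\in I^d$ be an adapted basis, completed with zeros. Every monomial $P$ of degree $j$ satisfies $P(\mathbf v)\in K_j(I)$. Conversely, by induction on $j$, every element of $K_j(I)$ has the form $P(\mathbf v)$, with $P$ in a bounded subset of $M_j$ that does not depend on $I$.

For $D<j\le2D$, such a $P$ can be written $\sum_iq_iP_i$, where the polynomials $q_i$ have bounded coefficients and are homogeneous of degree $j-\deg P_i\ge1$. Hence $K_j(I)\subseteq O(r_0)\langle I\rangle\subseteq\langle I\rangle$ if $r_0$ is small. By bilinearity, $\langle I\rangle*\langle I\rangle\subseteq\langle I\rangle$. Finally, $\langle I\rangle$ lies in every box containing $I$, in particular in $\kr(\rad I)$.
\end{proof}

By homogeneity, $\langle tI\rangle\subseteq t^D\langle I\rangle$ for $t\ge1$.

For a box $B$, put $\hB=\kh(1)+B\subseteq\kl$. The definition of a box gives
\begin{equation}\label{eq:bracket}
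[\hB,\hB]\subseteq O(1)\hB,\qquad \Ad(h)\hB\subseteq O_h(1)\hB\quad(h\in H).
\end{equation}
For $f\in C_c^\infty(X)$, set
\[
\|f\|_{B,k}=\sup\bigl\{\|\zeta_1\cdots\zeta_jf\|_\infty:0\le j\le k,\ \zeta_i\in\hB\bigr\}.
\]
Suppose that $B$ has non-empty interior in $\kr$. An adapted basis of $\hB$ then identifies $\kl$ with $\R^{\dim\kl}$, and we speak of \emph{adapted coordinates}. In these coordinates $\hB$ lies between the unit balls of $\ell^1$ and $\ell^\infty$. The structure constants are $O(1)$ by \eqref{eq:bracket}.

\begin{lemma}[Uniform local calculus]\label{lm:calculus}
There exists $c_0>0$ such that for every box $B$ with non-empty interior:
\begin{enumerate}
\item[a)] $\exp(c_0\hB)\subseteq\exp(B)H$.
\item[b)] Let $a$ be a smooth function supported in $c_0\hB$, and let $f\in C_c^\infty(X)$. Then $F(x)=\int a(\xi)f(\exp(\xi)x)\dd\xi$ satisfies $\|F\|_{B,k}\ll\|a\|_{C^k}\|f\|_\infty$. Here $\mathrm d\xi$ and $\|a\|_{C^k}$ refer to adapted coordinates.
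\end{enumerate}
\end{lemma}

\begin{proof}
The structure constants are bounded. So the Baker--Campbell--Hausdorff series converges on a fixed ball in adapted coordinates, with uniform bounds on all its derivatives. Item a) follows from the inverse function theorem applied to $(v,\xi)\mapsto\log(\exp v\exp\xi)$ on $\kr\times\kh$.

For $\zeta\in\hB$ we have $\exp(\xi)\exp(t\zeta)=\exp(\xi+tV_\zeta(\xi)+O(t^2))$, where
\[
V_\zeta(\xi)=\frac{\ad\xi}{1-e^{-\ad\xi}}\,\zeta
\]
has uniformly bounded derivatives on $c_0\hB$. Integration by parts shows that $\zeta F$ has the same form as $F$, with $-\operatorname{div}(aV_\zeta)$ in place of $a$. Item b) follows by iteration.
\end{proof}

\section{Displacements between sheets}\label{sec:rich}

We need pairs of nearby points of $Y$ that are both generic. The following notion records which displacements survive the removal of a small set.

\begin{definition}
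Let $\eta\in(0,1)$. A set $\Omega\subseteq\kr_G\smallsetminus\{0\}$ is \emph{$\eta$-rich} if every measurable $E\subseteq Y$ with $m_Y(E)\ge1-\eta$ contains two points $x$ and $\exp(v)x$ with $v\in\Omega$.
\end{definition}

If a union of $k$ sets is $\eta$-rich, then one of them is $\eta/k$-rich. The spectral gap repairs such losses at the cost of a bounded distortion.

\begin{lemma}[Amplification]\label{lm:amplify}
For every $\eta\in(0,1)$ there is a compact set $Q_\eta\subseteq H$, independent of $Y$, such that $\Ad(Q_\eta)\Omega$ is $1/3$-rich whenever $\Omega$ is $\eta$-rich.
\end{lemma}

\begin{proof}
Choose $j$ with $36\cdot4^{-j}\le\eta$, and let $Q_\eta$ be the support of $\sigma^{*j}$. Let $m_Y(E)\ge2/3$. By \eqref{eq:gap} and Chebyshev's inequality, the set of $x\in Y$ with $\sigma^{*j}\{h:hx\in E\}>1/2$ has measure at least $1-\eta$. So it contains $x$ and $\exp(v)x$ for some $v\in\Omega$. A single $h\in Q_\eta$ sends both points into $E$, and $h\exp(v)x=\exp(\Ad(h)v)hx$.
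\end{proof}

Set $\eta_0=10^{-3}$.

\begin{lemma}[Packing]\label{lm:packing}
There exists $c_1>0$ with the following property. Let $L\neq H$ be intermediate and $0<\rho\le r_0$. If $\kr_L(\rho)\smallsetminus\{0\}$ is not $\eta_0$-rich, there is $E^*\subseteq Y$ with $m_Y(E^*)\ge0.99$ such that $(v,x)\mapsto\exp(v)x$ is injective on $\kr_L(c_1\rho)\times E^*$. If moreover $Y$ lies in a periodic $L$-orbit $Z$, then $\rho\ll\rho(Y,Z)$.
\end{lemma}

\begin{proof}
Let $E$ be a set of measure at least $1-\eta_0$ containing no pair with displacement in $\kr_L(\rho)\smallsetminus\{0\}$. Fix a small ball $U$ around the identity in $H$. Let $E^*$ be the set of $x\in Y$ such that $hx\in E$ for at least $9/10$ of the elements $h\in U$. Markov's inequality gives $m_Y(E^*)\ge0.99$.

Suppose that $\exp(v)x=\exp(v')x'$ with $x,x'\in E^*$ and $v\ne v'$ in $\kr_L(c_1\rho)$. Then $x'=gx$, where $g=\exp(-v')\exp(v)$. For $h\in U$, use local product coordinates on $L$ to write
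\[
hg=\exp(w(h))\,\varphi(h),\qquad w(h)\in\kr_L,\quad\varphi(h)\in H.
\]
If $c_1$ is small, then $\|w(h)\|\le\rho$, and $\varphi$ is as $C^1$-close to the identity as we wish. Moreover $w(h)\ne0$. Otherwise $g$ would be a small element of $H$, and $\exp(v)=\exp(v')g$ would contradict the uniqueness of the coordinates.

Each of the conditions $hx'\in E$ and $\varphi(h)x\in E$ holds for more than half of the elements $h\in U$. So both hold for some $h$. As $hx'=\exp(w(h))\varphi(h)x$, this contradicts the choice of $E$.

For the last claim, injectivity and \eqref{eq:jac} give $\rho^{\dim\kr_L}\vol(Y)\ll\vol(Z)$.
\end{proof}

We sort displacements according to the subalgebra that they generate. For an intermediate $L\ne H$, let
\[
\Omega_L=\{v\in\kr_G:\ \kh\text{ and }v\text{ generate the Lie algebra }\kl\}\subseteq\kr_L.
\]
These finitely many sets are $\Ad(H)$-invariant, and they partition $\kr_G\smallsetminus\{0\}$.

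\begin{lemma}[Arithmetic of a displacement]\label{lm:arith}
There exists $a\ge1$ such that the following holds if $r_0$ is small enough. Let $v\in\Omega_L$ with $\|v\|\le r_0$, and suppose that $x\in Y\cap X_0$ and $\exp(v)x\in Y$. Then $Lx$ is periodic, and every box $B\subseteq\kr_L$ containing $v$ satisfies $\leb(B)\gg\vol(Y)^{-a}$.
\end{lemma}

\begin{proof}
Let $\kh'=\Ad(\exp(-v))\kh$, and let $\kl'\subseteq\kl$ be the subalgebra generated by $\kh$ and $\kh'$. We first show that $\kl'=\kl$. Write $\exp(-v)=\exp(\xi)\exp(w)$, with $\xi\in\kl'$ and $w$ in the Killing complement of $\kl'$, both of norm $O(r_0)$. Then $\Ad(\exp w)\kh\subseteq\kl'$. Projecting onto the complement gives $[w,\zeta]=O(\|w\|^2)$ for all $\zeta\in\kh(1)$. Since $\kh$ has trivial centralizer, $\|w\|\ll\|w\|^2$, so $w=0$. Thus $v=-\xi\in\kl'$, and $\kl'=\kl$.

Apply Proposition \ref{pr:EMV} d) at $x$ and at $\exp(v)x$. Both $\kh$ and $\kh'$ meet $\kg_x$ in lattices of covolume $\ll\vol(Y)^{O(1)}$. In particular, the semisimple algebra $\kl$ is rational with respect to $\kg_x$. By the theorem of Borel and Harish-Chandra, $Lx$ is periodic.

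Since $x\in X_0$, Minkowski's second theorem gives bases of $\kh$ and $\kh'$ made of vectors of $\kg_x$ of norm $\ll\vol(Y)^{O(1)}$. Their iterated brackets of length at most $n$ span $\kl$. Select a basis of $\kl$ among them. It consists of vectors of $\kg_x$, so its exterior product has norm $\gg1$. On the other hand, $v\in B$ and \eqref{eq:bracket} give $\kh'(1)\subseteq O(1)\hB$. By \eqref{eq:bracket} again, the selected basis lies in $O(\vol(Y)^{O(1)})\hB$. Hence $\leb(B)\simeq\leb(\hB)\gg\vol(Y)^{-O(1)}$.
\end{proof}

This volume bound is crude. It will only serve to keep the radius of the extremal box away from $r_0$, and it causes no loss in the final scale.

\section{Shearing and smoothing inside a box}\label{sec:shear}

We return to the notation of Section \ref{sec:boxes}. We first show that displacements between generic points give directions of almost invariance for $m_Y$. We then show that almost invariance along a whole box implies equidistribution.

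Let $B\subseteq\kr$ be a box with non-empty interior. For $w\in\kl$ and $k\ge1$, define the \emph{defect}
\[
e_k(w)=\sup\bigl\{|m_Y(wf)|:f\in C_c^\infty(X),\ \|f\|_{B,k}\le1\bigr\}.
\]
It is a seminorm that vanishes on $\kh$, and $e_{k+1}\le e_k$. We record that
\begin{align}
e_k(Aw)&\ll e_k(w)&&(A\in\cA_1,\ w\in\kr),\label{eq:eA}\\
e_{k+1}(v*w)&\le e_k(v)+e_k(w)&&(v,w\in B).\label{eq:ebr}
\end{align}
For \eqref{eq:eA}, invariance of $m_Y$ gives $m_Y((\Ad(h)w)f)=m_Y(w(f\circ h))$ for $h\in H$. By \eqref{eq:bracket}, $\|f\circ h\|_{B,k}\ll_h\|f\|_{B,k}$. It remains to write $A$ as a bounded linear combination of finitely many fixed operators $\Ad(h)$. For \eqref{eq:ebr}, use $[v,w]f=w(vf)-v(wf)$, together with $\|vf\|_{B,k},\|wf\|_{B,k}\le\|f\|_{B,k+1}$.

\subsection{Shearing}

\begin{proposition}[Shearing]\label{pr:shear}
There exists $b\ge1$ such that for every small enough $\delta>0$, there is a central element $S=S_\delta$ of $\cA$, with $\|S\|\le1$ and $\|S^{-1}\|\le\delta^{-b}$, that has the following property. For every box $B$ with non-empty interior, there is $E\subseteq Y$ with $m_Y(E)\ge1-O(\delta)$ such that
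\[
w\in B,\quad x\in E,\quad\exp(Sw)x\in E\qquad\Longrightarrow\qquad e_2(w)\ll\delta.
\]
\end{proposition}

\begin{proof}
Let $k_\lambda$ be the largest integer such that $\ad(\mathsf n)^{k_\lambda}$ is non-zero on $\kr_\lambda$. The action of $\kh$ on $\kr_\lambda$ is non-trivial, and $\mathsf n$ lies in no proper ideal of $\kh$. Hence $k_\lambda\ge1$. Set $T=\delta^{-1-5/\kappa}$, and define $S,P\in\cA$ by
\[
S|_{\kr_\lambda}=\delta\,T^{-k_\lambda},\qquad P|_{\kr_\lambda}=\ad(\mathsf n)^{k_\lambda}/k_\lambda!\,.
\]
The bounds on $S$ and $S^{-1}$ are clear. For $t\in[T,(1+\delta)T]$, expanding the exponential gives
\begin{equation}\label{eq:drift}
\Ad(u_t)S=\delta(P+R_t),\qquad R_t\in\cA,\quad\|R_t\|\ll\delta.
\end{equation}
The element $P$ is non-zero in each simple factor of $\cA$, so it generates $\cA$ as a two-sided ideal. We may therefore fix $A_i\in\cA$ and $h_i\in H$, independent of $\delta$ and $B$, such that
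\begin{equation}\label{eq:ideal}
\operatorname{Id}_\kr=\sum\nolimits_iA_i\,P\Ad(h_i).
\end{equation}

\emph{Choice of test functions.} Consider the linear forms $w\mapsto m_Y(wf)$ on $\kr$, for $\|f\|_{B,2}\le1$. Among them, choose a basis of their span whose determinant is at least half of the supremum. This yields at most $d$ functions $f_j$, with $\|f_j\|_{B,2}\le1$, such that
\begin{equation}\label{eq:tests}
e_2(w)\le2\sum\nolimits_j|m_Y(wf_j)|\qquad(w\in\kr).
\end{equation}

\emph{Generic points.} Let $(w_l)$ be an adapted basis of $B$. Write $\mathsf M\phi(x)$ for the average of $\phi(u_tx)$ over $t\in[T,(1+\delta)T]$. Let $\phi$ be one of the boundedly many functions $f_j$ and $w_lf_j$. Then $\phi$ and $\mathsf k\phi$ are $O(1)$, so Proposition \ref{pr:EMV} c) gives
\[
\|\mathsf M\phi-m_Y(\phi)\|^2_{L^2(m_Y)}\ll(\delta T)^{-\kappa}=\delta^5.
\]
Hence there is $E_1\subseteq Y$ of measure $1-O(\delta)$ on which $|\mathsf M\phi-m_Y(\phi)|\le\delta^2$ for all these $\phi$.

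\emph{Comparison of two trajectories.} Let $w\in O(1)B$, and suppose that $x$ and $y=\exp(Sw)x$ lie in $E_1$. By \eqref{eq:drift}, $u_ty=\exp(\delta Pw+\delta R_tw)u_tx$, with $Pw\in O(1)B$ and $R_tw\in O(\delta)B$. Taylor's formula, averaged over $t$, gives
\[
\mathsf Mf_j(y)=\mathsf Mf_j(x)+\delta\,\mathsf M\bigl((Pw)f_j\bigr)(x)+O(\delta^2).
\]
The two averages of $f_j$ differ by at most $2\delta^2$. Also, $Pw$ is a bounded combination of the $w_l$. We deduce $|m_Y((Pw)f_j)|\ll\delta$, and then $e_2(Pw)\ll\delta$ by \eqref{eq:tests}.

Finally, set $E=\bigcap_ih_i^{-1}E_1$. Suppose that $w\in B$ and $x,\exp(Sw)x\in E$. Since $S$ is central, the points $h_ix$ and $\exp(S\Ad(h_i)w)h_ix$ lie in $E_1$. So $e_2(P\Ad(h_i)w)\ll\delta$ for every $i$. By \eqref{eq:ideal} and \eqref{eq:eA}, $e_2(w)\ll\delta$.
\end{proof}

\subsection{Smoothing}

\begin{proposition}[Smoothing]\label{pr:smooth}
Suppose that $Y$ lies in a periodic $L$-orbit $Z$. Let $B$ be a box with non-empty interior such that $e_{D+1}(w)\le\eps$ for all $w\in B$. Then
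\[
\cW_r(m_Y,m_Z)\ll\sqrt\eps+\rad(B)/r\qquad(0<r\le1).
\]
Moreover, if $\eps$ is smaller than a suitable constant, then $\leb(B)\gg\rho(Y,Z)^d$.
\end{proposition}

\begin{proof}
Let $(\xi_i)$ be an adapted basis of $\hB$. As the defect vanishes on $\kh$, we have $e_{D+1}(\xi_i)\le\eps$. In adapted coordinates, take a smooth probability density $\psi$, independent of $B$, supported in the $\ell^1$-ball of radius $c_0$. Define a probability measure $\nu$ on $Z$ by
\[
\nu(f)=\iint f(\exp(\xi)x)\,\psi(\xi)\dd\xi\dd m_Y(x).
\]
It is absolutely continuous with respect to $m_Z$.

We claim that $\nu$ is almost $H$-invariant in total variation. Let $\zeta\in\kh(1)$, and write $\Ad(\exp(-\xi))\zeta=\sum_ia_i(\xi)\xi_i$. The functions $a_i$ have uniformly bounded derivatives on the support of $\psi$. For $f\in C_c^\infty(X)$,
\[
\nu(\zeta f)=\sum_im_Y(\xi_iF_i),\qquad F_i(x)=\int a_i(\xi)\psi(\xi)f(\exp(\xi)x)\dd\xi .
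\]
Lemma \ref{lm:calculus} b) gives $\|F_i\|_{B,D+1}\ll\|f\|_\infty$, whence $|\nu(\zeta f)|\ll\eps\|f\|_\infty$. Integrating along one-parameter subgroups, we get $\|h_*\nu-\nu\|_{\mathrm{TV}}\ll\eps$ for all $h$ in the support of $\sigma$.

Let $\phi=(\mathrm d\nu/\mathrm dm_Z)^{1/2}$, a non-negative unit vector in $L^2(m_Z)$. The inequality $(s-t)^2\le|s^2-t^2|$, valid for $s,t\ge0$, gives $\|h\phi-\phi\|_2\ll\sqrt\eps$ for the same $h$. By \eqref{eq:gap}, $\phi$ is within $O(\sqrt\eps)$ of its mean, and hence of $1$. Therefore
\begin{equation}\label{eq:TV}
\|\nu-m_Z\|_{\mathrm{TV}}\le\|\phi-1\|_2\,\|\phi+1\|_2\ll\sqrt\eps .
\end{equation}

Every element of $\exp(c_0\hB)$ is within $O(\rad B)$ of $H$, and $m_Y$ is $H$-invariant. So $|\nu(f)-m_Y(f)|\ll\rad(B)\Lip(f)$. With \eqref{eq:TV}, this proves the first assertion.

By Lemma \ref{lm:calculus} a), $\nu$ is carried by $\exp(B)Y$. For small $\eps$, \eqref{eq:TV} shows that this set has $m_Z$-measure at least $1/2$. Then \eqref{eq:jac} gives $\vol(Z)\ll\leb(B)\vol(Y)$, which is the second assertion.
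\end{proof}

\section{The extremal box}\label{sec:extremal}

We now find a box to which Proposition \ref{pr:smooth} applies. The outcome is that sheets cannot typically be closer than the even spacing, and that equidistribution begins right above that spacing.

\begin{proposition}\label{pr:extremal}
There exist $\rho_1,c>0$ with the following property. Let $L\ne H$ be intermediate, and let $0<\rho\le\rho_1$ satisfy $\vol(Y)\le\rho^{-n}$. Suppose that $\Omega_L\cap\kr_L(\rho)$ is $1/3$-rich. Then the $L$-orbit $Z$ containing $Y$ is periodic, $\rho(Y,Z)\ll\rho$, and
\[
\cW_r(m_Y,m_Z)\ll\frac{\rho}{\rho(Y,Z)}\Bigl(\frac\rho r\Bigr)^c\qquad(0<r\le1).
\]
\end{proposition}

\begin{proof}
Richness, applied to $Y\cap X_0$, and Lemma \ref{lm:arith} show that $Z$ is periodic. Let $\delta_0$ be a small constant. Consider any $\delta\in(0,\delta_0]$ such that
\begin{equation}\label{eq:R}
R:=\delta^{-b}\rho\le\rho^{1/2},
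\end{equation}
and let $S=S_\delta$.

\emph{Step 1: choice of the box.} Call a box $B\subseteq\kr=\kr_L$ \emph{admissible} if $SB\cap\Omega_L$ is $1/3$-rich. The ball $\kr(R)$ is admissible, since $S\kr(R)\supseteq\kr(\rho)$. As $SB\subseteq B$, Lemma \ref{lm:arith} shows that every admissible box satisfies $\leb(B)\gg\rho^{an}$. In particular, it has non-empty interior.

Put $q=4an$ and
\[
\Phi(B)=\leb(B)\,\rad(B)^q .
\]
The infimum of $\Phi$ over admissible boxes is positive, because $\rad(B)^d\gg\leb(B)$. Choose an admissible box $B$ for which $\Phi(B)$ is at most twice this infimum. Comparison with $\kr(R)$ gives
\begin{equation}\label{eq:compare}
\leb(B)\rad(B)^q\ll R^{d+q}.
\end{equation}
Hence $\rad(B)^q\ll\rho^{q/2-an}$, that is, $\rad(B)\ll\rho^{1/4}$.

\emph{Step 2: the directions of almost invariance generate $B$.} All defects are now taken with respect to $B$. For a large constant $C_1$, consider the body
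\[
I=\{w\in B:\ e_2(Aw)\le C_1\delta\text{ for all }A\in\cA_1\}.
\]
Let $E$ be the set given by Proposition \ref{pr:shear}. Its measure is at least $11/12$ if $\delta_0$ is small. If $m_Y(E')\ge3/4$, then $m_Y(E\cap E')\ge2/3$. So $E\cap E'$ contains a pair with displacement $Sw\in\Omega_L$ for some $w\in B$. By Proposition \ref{pr:shear} and \eqref{eq:eA}, $w\in I$. This proves that $SI\cap\Omega_L$ is $1/4$-rich.

Since $S$ is central and $\Omega_L$ is $\Ad(H)$-invariant, Lemma \ref{lm:amplify} gives a constant $C_2\ge1$ such that $S(C_2I)\cap\Omega_L$ is $1/3$-rich. If $\rho_1$ is small, then $C_2\rad(B)\le r_0$ by Step 1. By Lemma \ref{lm:hull}, $B'=\langle C_2I\rangle$ is then an admissible box, and $\rad(B')\le C_2\rad(B)$.

The choice of $B$ gives $\Phi(B')\ge\Phi(B)/2$, so $\leb(B')\gg\leb(B)$. As $B'\subseteq C_2^D\langle I\rangle$, we get $\leb\langle I\rangle\gg\leb(B)$. But $\langle I\rangle\subseteq B$, and nested symmetric convex bodies of comparable volumes are comparable. Thus
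\begin{equation}\label{eq:generate}
B\subseteq O(1)\langle I\rangle .
\end{equation}

The bodies $K_j(I)$ lie in $B$. By \eqref{eq:eA}, \eqref{eq:ebr} and induction, $e_{j+1}\ll\delta$ on $K_j(I)$ for $1\le j\le D$. With \eqref{eq:generate}, this gives $e_{D+1}\ll\delta$ on $B$.

\emph{Step 3: the size of $B$.} If $\delta_0$ is small enough, Proposition \ref{pr:smooth} now yields
\begin{equation}\label{eq:output}
\leb(B)\gg\rho(Y,Z)^d,\qquad\cW_r(m_Y,m_Z)\ll\sqrt\delta+\rad(B)/r .
\end{equation}
The first bound implies $\rad(B)\gg\rho(Y,Z)$. Then \eqref{eq:compare} gives $\rho(Y,Z)\ll R$. The value $\delta=\delta_0$ satisfies \eqref{eq:R} if $\rho_1$ is small, and it gives $\rho(Y,Z)\ll\rho$.

For general $\delta$, we combine \eqref{eq:compare}, \eqref{eq:output} and $d\le q$ to obtain
\[
\rad(B)\ll R\Bigl(\frac R{\rho(Y,Z)}\Bigr)^{d/q}\ll\delta^{-2b}\rho\,\frac{\rho}{\rho(Y,Z)} .
\]
Take $\delta=(\rho/r)^{1/(4b)}$. Condition \eqref{eq:R} holds because $r\le1$. If $\delta\le\delta_0$, then \eqref{eq:output} gives the desired estimate with $c=1/(8b)$. If $\delta>\delta_0$, the estimate is trivial.
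\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:key}]
Let $C_3\geq 1$ be larger than the implied constant in the last claim of Lemma \ref{lm:packing}. We first record the following, for a small constant $\rho_2\le r_0$ and a large constant $C_4$.

\smallskip
\noindent$(\star)$ \emph{Suppose that $\rho\le\min(\rho_2,C_3\rho_Y)$ and that $\kr_G(\rho)\smallsetminus\{0\}$ is $\eta_0$-rich. Then Proposition \ref{pr:extremal} applies to some $L$, with $C_4\rho$ in place of $\rho$.}
\smallskip

Indeed, one of the finitely many sets $\Omega_L\cap\kr_G(\rho)$ is $\eta$-rich for a fixed $\eta>0$. By Lemma \ref{lm:amplify}, $\Omega_L\cap\kr_L(C_4\rho)$ is then $1/3$-rich. Moreover, $\rho\le C_3\rho(Y,X)$ gives $\vol(Y)\ll\rho^{-\codim Y}$. As $\codim Y<n$, we have $\vol(Y)\le(C_4\rho)^{-n}$ and $C_4\rho\le\rho_1$ once $\rho_2$ is small. This proves $(\star)$.

For item a), put $\rho=C_3\rho_Y$. If $\rho>\rho_2$, the claim is trivial with $Z=X$. Otherwise $\rho_Y=\rho(Y,Z_0)$ for some periodic $Z_0\supsetneq Y$. By Lemma \ref{lm:packing} applied in $Z_0$, and by the choice of $C_3$, the set $\kr_G(\rho)\smallsetminus\{0\}$ is $\eta_0$-rich. So $(\star)$ provides a periodic orbit $Z\supsetneq Y$. The definition of $\rho_Y$ gives $\rho(Y,Z)\ge\rho_Y\gg\rho$. The estimate of Proposition \ref{pr:extremal} therefore reads $\cW_r(m_Y,m_Z)\ll(\rho_Y/r)^c$.

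For item b), put $\rho=c_2\rho_Y$ with $0<c_2\le\rho_2$. If $\kr_G(\rho)\smallsetminus\{0\}$ were $\eta_0$-rich, then $(\star)$ would provide $Z\supsetneq Y$ with
\[
\rho_Y\le\rho(Y,Z)\ll c_2\rho_Y,
\]
where the implied constant does not depend on $c_2$. This is absurd for small $c_2$. So the set is not $\eta_0$-rich, and Lemma \ref{lm:packing} with $L=G$ concludes the proof.
\end{proof}

\end{document}
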